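\documentclass[11pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm,enumerate}
\newtheorem{satz}{Theorem}[section]
\newtheorem{defin}[satz]{Definition}
\newtheorem{hl}[satz]{Proposition}
\newtheorem{lem}[satz]{Lemma}
\newtheorem{ko}[satz]{Corollary}
\newcommand{\eop}{{\hfill $\Box$ \vspace{2mm}}}
\newcommand{\tM}{\widetilde M}
\newcommand{\F}{\mathbb F}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\begin{document}

\title{Expansive Geodesic Flows And Asphericity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study what the topological dynamics of a geodesic flow says about the underlying manifold. C. Pries showed that equicontinuity forces a finite fundamental group. At the opposite extreme, M. Paternain showed that a surface with expansive geodesic flow has no conjugate points, and is therefore aspherical. We extend this topological conclusion to every dimension $n\ge4$: a closed Riemannian manifold with expansive geodesic flow is aspherical. Nothing is assumed about curvature, conjugate points or closed geodesics. In particular no metric on a sphere, or on any other simply connected closed manifold of dimension at least $4$, has an expansive geodesic flow. In dimension $3$ we prove the theorem under an extra hypothesis. We do not decide whether expansiveness excludes conjugate points.
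\end{abstract}

\section{Introduction}

Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold of dimension $n\ge3$, $\tM$ is its universal cover, and $\pi:S\tM\to\tM$ is the unit tangent bundle. We rescale so that the injectivity radius exceeds $100$ and balls of radius $10$ are convex and nearly Euclidean. Coefficients lie in a field $\F$, and Koszul signs are suppressed. $\Lambda$ is the free loop space of $\tM$ and $\Lambda^{<R}$ is the set of loops shorter than $R$. For $a\in H^m(\tM)$, the class $\bar a\in H^{m-1}(\Lambda)$ is obtained by integrating $a$ along loops.

Pries \cite{Pr} asks how much geometry the dynamics of the geodesic flow carries, and contrasts equicontinuity with expansiveness. Anosov geodesic flows have no conjugate points by Klingenberg's theorem \cite{Kl}; see also \cite{Ma,AM}. Paternain \cite{Pa} proved the same for expansive geodesic flows on surfaces. Ruggiero \cite{Ru} treated flows that stay expansive under perturbation. These arguments rest on an invariant splitting or on the topology of the plane, and neither is available for an expansive flow in higher dimension.

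We use chains of broken geodesics instead. Expansiveness prevents many small modifications of a long geodesic from adding up to the removal of a loop. This lets us build a model of the path complex out of maps which almost preserve the initial direction. Hence $H^*(S\tM)$ acts on the model, and this action is incompatible with higher homotopy groups.

In section 2 we draw the only consequence of expansiveness that we need. In section 3 we compute the maps between complexes of broken geodesics. In section 4 we build the model, and in section 5 we study the action of $H^*(S\tM)$. The main theorem is proved in section 6. The last section treats dimension $3$ and says what remains open.

\section{Expansive Behavior}

\begin{defin}[\cite{BW}]
The geodesic flow $\Phi$ on $SM$ is expansive if for every $\eta>0$ there is $\eta'>0$ with the following property. If $s$ is continuous, $s(0)=0$ and $d(\Phi_tv,\Phi_{s(t)}w)\le\eta'$ for all $t\in\mathbb R$, then $w=\Phi_tv$ for some $|t|<\eta$.
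\end{defin}

From now on $\Phi$ is expansive.

\begin{defin}
A $\delta$-geodesic is a broken geodesic in $\tM$, with constant speed $\le1$ on each edge, such that all edges have length $\ge1/4$, the squares of the angles add up to at most $\delta^2$, and the total time exceeds the length by at most $\delta$. A matching of width $w$ for $(c,c')$ on an interval $I$ is an increasing continuous function $\varphi$ with $d(c(\varphi(t)),c'(t))\le w$ on $I$.
\end{defin}

\begin{lem}\label{gap}
There are $0<\epsilon<10^{-4}$, $0<\delta<\epsilon/10$ and $l>0$ with the following property. Let $\varphi$ be a matching of width $100\epsilon$ on $[t_1,t_2]$ for two $\delta$-geodesics. For integers $k\in[t_1+l,t_2-l]$ let $\varphi'(k)$ minimize $d(c(\cdot),c'(k))$ on $[\varphi(k)-1,\varphi(k)+1]$, and interpolate linearly. Then $\varphi'$ is a matching of width $\epsilon$.
\end{lem}
Proof: If two complete geodesics have a matching of width $200\epsilon$, their velocities at matched points are $O(\epsilon)$-close. For small $\epsilon$, expansiveness shows that they differ only by a small shift of time. Let $\delta\to0$ and $l\to\infty$. After applying deck transformations, any sequence of pairs as in the statement, centered at $k$, subconverges to two such geodesics. So on $[k-2,k+2]$ the curve $c'$ is $o(1)$-close to a time shift of $c$, and this gives the claim.\eop

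We fix these constants and a free ultrafilter on $\mathbb N$. Limits as $N\to\infty$, the symbol $o(\cdot)$ and the words ``almost all $N$'' refer to this ultrafilter. A \emph{pair} is a sequence $(c_N,c_N')$ of pairs of $\delta$-geodesics with a common initial point, defined at least on $[0,N]$. We omit the index.

\begin{defin}\label{adm}
A pair is $B$-admissible if there are matchings $\varphi$ of width $\epsilon$ on intervals $[o(N),N-o(N)]$ and a nondecreasing function $\sigma:(0,1)\to[0,B]$ such that
\begin{enumerate}
\item as functions of $u\in(0,1)$, we have $\varphi(uN)-uN\to\sigma(u)$ and $d(c(\varphi(uN)),c'(uN))\to0$ in measure;
\item the number $\rho=\int_0^1\sigma$ satisfies $\rho\le1$ and $\lim d(c(1),c'(1))^2\le B\rho$.
\end{enumerate}
We call $\rho$ the delay of the pair.
\end{defin}

\begin{lem}\label{pairs}
\begin{enumerate}
\item The function $\sigma$ is determined almost everywhere by the pair. If $c=c'$ on $[0,j]$, then $\sigma=0$ on $(0,\lim j/N)$.
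\item If $(c,c')$ and $(c',c'')$ are $B$- and $B'$-admissible with $\rho+\rho'\le1$, then $(c,c'')$ is $(B+B')$-admissible with delay $\rho+\rho'$.
\item Let $(c,c')$ be $B$-admissible, with vertices at the integer times of $[0,N]$, and let the vertices $0,\dots,j$ of the two curves agree, $j\le N$. Replace these by other common vertices. If the new curves are $\delta$-geodesics, they form a $B$-admissible pair with the same delay.
\end{enumerate}
\end{lem}
Proof: 1. We have $\sigma(0+)\le\rho\le1$, so two matchings as in definition \ref{adm} differ by less than $2$ at some time. If $5\epsilon\le|s-s'|\le2$, then $d(c(s),c(s'))>2\epsilon$. By continuity the two matchings differ by less than $5\epsilon$ everywhere. By condition 1 their difference then tends to zero in measure. On a common initial part we compare in the same way with the identity.

2. Compose the matchings and apply lemma \ref{gap}. On all but $o(N)$ unit intervals the matched pieces of the three curves are $o(1)$-close to one unit speed geodesic segment, and the matchings are $o(1)$-close to bounded translations. So the functions $\sigma$ add, and the passage to $\varphi'$ does not change the limits. Condition 2 follows from the Cauchy--Schwarz inequality.

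3. If $j=o(N)$, keep $\varphi$. If $j=N-o(N)$, use the identity. Otherwise the proof of 1 gives $|\varphi(j)-j|\le5\epsilon$, hence $|\varphi(t)-t|\le20\epsilon$ on $[j,j+2]$. Use the identity up to time $j+1$ and $\varphi$ after time $j+2$, and interpolate linearly. This matching has width at most $100\epsilon$, so lemma \ref{gap} applies. By 1 the function $\sigma$ is unchanged. The distance $d(c(1),c'(1))$ is unchanged or zero.\eop

\section{Chains Of Broken Geodesics}

This section does not use expansiveness. We need chain maps that have a support, so we work with sheaves; see \cite[Chapters II and III]{KS}.

Let $P$ be a finite dimensional locally compact metrizable space with a proper map $(x,y):P\to\tM^2$. A \emph{complex on $P$} is a bounded complex of injective sheaves of $\F$-vector spaces. An \emph{operator} $F\to F'$ between complexes on $P$ and $P'$ is a graded map of their direct images on $\tM^2$. The cohomology of the complex of operators is $\Hom^*$ in the derived category of $\tM^2$. We use four standard facts.

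\begin{enumerate}[(O1)]
\item The operators are the sections of a complex of flabby sheaves on the fibre product $Z=P\times_{\tM^2}P'$. This complex represents $R\mathcal Hom(q^{-1}F,q'^!F')$, where $q,q'$ are the projections. So an operator has a closed support in $Z$. Supports compose like relations. An operator supported in a union of two closed sets is a sum of operators supported in each.
\item Let $C(P)$ be the dualizing complex, that is, the complex of Borel--Moore chains. For closed $Q\subset P$ put $C(P,Q)=C(P)/C(Q)$. A continuous map of pairs over $\tM^2$ gives a chain map supported on its graph. A homotopy gives a chain homotopy supported on its track.
\item Let $P$ be an oriented $d$-manifold with interior $P^\circ$, so that $C(P)\simeq\F_{P^\circ}[d]$. Then the operators $C(P)\to C(P')$ supported in a closed set $S\subset Z$ have cohomology $H^{BM}_{d-j}(S\cap(P^\circ\times P'))$ in degree $j$.
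\item Convolution $F\circ L$ with a kernel $L$ on $\tM^2$ of the kind defined below is represented on $P\times\tM$ by $\mathcal Hom(\check L,p^!F)$. Here $\check L$ is the pullback of the kernel of cochains dual to $L$, and $p$ is the projection to $P$. Tensoring with a local system on $\tM^2$ is represented in the same way. These are additive functors on complexes of injective sheaves. They act on operators without enlarging the support in $P\times P'$.
\end{enumerate}

For radii $\mathbf r=(r_1,\dots,r_k)$ in $(0,1]$, let $P(\mathbf r)$ be the space of polygons $(q_0,\dots,q_k)$ in $\tM$ with $d(q_{i-1},q_i)\le r_i$, and put $(x,y)=(q_0,q_k)$. It is an iterated ball bundle over $\tM$. Inscribing polygons as in \cite[\S16]{Mi} shows that it is homotopy equivalent over $\tM^2$ to the space of paths of length at most $t=\sum r_i$. So the direct image $K_t$ of $C(P(\mathbf r))$ depends only on $t$, and $K_s\circ K_t=K_{s+t}$. For $s<t$ we have the triangle
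$$K_s\longrightarrow K_t\stackrel{\kappa}{\longrightarrow}K(s,t)\stackrel{\partial}{\longrightarrow}K_s[1],$$
where $K(s,t)$ consists of the relative chains. Let $\cD$ be the triangulated category generated by the $K_t$, $t>0$. The map induced by inclusion
\begin{equation}\label{zero}
K_u\circ K(s,s+R)\to K_v\circ K(s,s+R)\quad\mbox{is zero if }v-u\ge R .
\end{equation}

Let $P,P'$ be polygon spaces whose first $k$ radii agree. For $S\subset Z$ let $S_j$ be the set of pairs in $S$ whose vertices $0,\dots,j$ agree. Call $S$ \emph{saturated} if, for all $j<k$, replacing these common vertices in a pair of $S_j$ by other common vertices (within $Z$) gives a pair of $S$. The saturation of a closed set is closed.

\begin{lem}\label{peel}
If $S$ is closed and saturated, the inclusion of the operators $C(P)\to C(P')$ supported in $S_k$ into those supported in $S$ is a quasi-isomorphism. Convolution with $K_t$, on either side, is fully faithful on $\cD$.
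\end{lem}
Proof: We have $S=S_0$. By (O3) it suffices to show that $(S_j\setminus S_{j+1})\cap(P^\circ\times P')$ has no compactly supported cohomology for $j<k$. Consider the map which forgets the common vertices $0,\dots,j$. By saturation, each fibre is an iterated bundle of open balls over
$$B(q_{j+1},r_{j+1})\cap\overline B(q'_{j+1},r_{j+1}),\qquad q_{j+1}\ne q'_{j+1}.$$
If this set is not empty, it is a compact convex set with the cap $\partial B(q_{j+1},r_{j+1})\cap\overline B(q'_{j+1},r_{j+1})$ removed. The cap is a closed disc, since $d(\cdot,q'_{j+1})$ has only two critical points on that sphere. So all fibres have vanishing $H_c^*$, and the first claim follows.

Take $S=Z$. Then $Z_k\cap(P^\circ\times P')$ is an oriented bundle of open balls over the corresponding space for the remaining edges, and pulling back a class is the map $\phi\mapsto1\circ\phi$. This proves the second claim for left convolution. For right convolution reverse the polygons.\eop

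\begin{lem}\label{hom}
For $t>s$ we have $\Hom^j(K_t,K_s)=H^{j-n}(\Lambda^{<t-s})$. Left convolution preserves these classes. Composition with an inclusion, on either side, is restriction to shorter loops.
\end{lem}
Proof: Represent $K_s$ by $P(\mathbf r)$ and $K_t$ by $P(\mathbf r,\mathbf r')$. The pairs in $Z_k\cap(P^\circ\times P')$ are the $(q\lambda,q)$ with $q\in P(\mathbf r)^\circ$ and $\lambda\in P(\mathbf r')^\circ$ closed. They form an oriented manifold of dimension $\dim P-n$ which is homotopy equivalent to $\Lambda^{<t-s}$. Apply lemma \ref{peel}, (O3) and Poincar\'e duality. The statements on left convolution and on shrinking $\mathbf r'$ are clear from this description. Finally, let $\iota$ add constant edges on the left. Then $\iota\phi=(1\circ\phi)\iota$, so enlarging the target has the same effect as shrinking the source.\eop

In sections 3 to 5 we assume
$$(*)\qquad n\ge4,\quad\mbox{or}\quad n=3\mbox{ and every }\Lambda^{<R}\mbox{ is connected}.$$

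\begin{ko}\label{ext}
If $s'<t'<s<t$, then $\Hom^2(K(s,t),K(s',t'))=0$.
\end{ko}
Proof: Let $w<s$. By lemma \ref{hom}, $\Hom^j(K(s,t),K_w)$ vanishes for $j<n$. For $j=n$ it is the kernel of $H^0(\Lambda^{<t-w})\to H^0(\Lambda^{<s-w})$. By $(*)$ it therefore vanishes for $j=2,3$. Now use the triangle for $K(s',t')$.\eop

Fix $a\in H^m(\tM)$ and put $\nu=x^*a-y^*a\in H^m(\tM^2)$. Tensoring with the fibre of $\nu:\F\to\F[m]$ gives a functor $F\mapsto F^a$ and a natural triangle
$$F[m-1]\longrightarrow F^a\longrightarrow F\stackrel{\nu}{\longrightarrow}F[m].$$
The identity $\nu(x,y)=\nu(x,z)+\nu(z,y)$ gives, by Baer sum, a natural map
$$\mu:F^a\circ L^a\to(F\circ L)^a$$
over the identity of $F\circ L$. On $F^a\circ L[m-1]$ it is the projection to $F\circ L[m-1]$ followed by the inclusion.

A \emph{transport} is a section $D:F\to F^a$. If one exists, then $F[m-1]\to F^a$ is split injective. On a polygon space $x$ and $y$ are homotopic along the polygon. This gives transports on $K_t$ and $K(s,t)$ which commute with $\kappa$ and $\partial$. For a morphism $\phi$ between such objects, $\phi^aD-D\phi$ factors through a unique morphism $\{\phi\}$ of degree $\deg\phi+m-1$. On the pairs $(q\lambda,q)$ of lemma \ref{hom}, the two trivializations of $\nu$ differ by the integral of $a$ along $\lambda$. Hence
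\begin{equation}\label{bracket}
\{\phi\}=\pm\,\bar a\cup\phi\qquad\mbox{for }\phi\in\Hom^*(K_t,K_s)=H^{*-n}(\Lambda^{<t-s}).
\end{equation}

\section{A Model With Small Delay}

Fix a small $\tau>0$. For $i\ge0$ and large $N$ put $t_i=2N-i\tau$. Let $P_i$ be the polygon space with $N$ radii $1$ followed by $N$ radii $1-i\tau/N$. The complex $R_i=C(P_i,P_{i+1})$ represents $K(t_{i+1},t_i)$. We parametrize its polygons so that each edge takes time equal to its radius.

\begin{lem}\label{slab}
If $\tau$ is small enough, there are complexes $E_i$ supported on $\delta$-geodesics, inverse homotopy equivalences $\alpha:E_i\to R_i$ and $\beta:R_i\to E_i$, and a homotopy $h$ from $\beta\alpha$ to $1$, with the following property. All pairs in the supports of $\alpha,\beta,h$ are $C$-admissible, with delay at most $1/100$, for a constant $C=C(M)$.
\end{lem}
Proof: Let $\ell$ be the length and $Q_i=P_i\cap\{\ell\le t_{i+1}\}$. On $P_i\cap\{\ell\ge t_{i+2}\}$ all edges are longer than $1/2$. There $\ell$ is smooth, and we take its gradient with respect to the inner vertices. The number $|\nabla\ell|^2$ is comparable to the sum of the squared angles, and the Hessian is bounded independently of $N$. Moving a vertex along $-\nabla\ell$ lengthens neither adjacent edge. So the semiflow $\psi$ of $-\nabla\ell$, cut off between the levels $t_{i+1}$ and $t_{i+2}$, preserves $P_i$ and $Q_i$. Put
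$$E_i=C(\psi_1(P_i)\cup Q_i,\;Q_i),$$
and parametrize its polygons by arc length. If $\ell(\psi_1q)\ge t_{i+1}$, then $\int_0^1|\nabla\ell(\psi_sq)|^2ds\le\tau$. Hence, for $s\in[0,1]$,
$$|\nabla\ell(\psi_sq)|^2\le C\tau,\qquad\sum_jd(q_j,(\psi_sq)_j)^2\le\tau .$$
In particular $E_i$ is supported on $\delta$-geodesics.

For $q\in P_i$ let $g(q)$ be the inscribed polygon with vertices at the arc lengths $0,1,\dots,N$ and the other vertices equally spaced. (Vertices beyond the end of $q$ are put at its end.) Interpolating the arc length positions linearly gives a homotopy $g_s$ from the identity to $g$. It preserves $P_i$, $P_{i+1}$ and $Q_i$, and $g(Q_i)\subset P_{i+1}$. So $g$ and $\psi_1$ induce inverse equivalences $\alpha$ and $\beta$. The homotopy $h$ is induced by $\psi_s$ followed by $\psi_1g_s$.

On the supports, each of these moves has an obvious matching of width at most $C\sqrt\tau$. The squared displacements of the edges add up to at most $C\tau$. For $\alpha$ the time shift vanishes on $[0,N]$ and $c(1)=c'(1)$. For the other moves, the time shift at a vertex of the new polygon is the time lost up to that vertex. It is nondecreasing along the polygon and lies in $[0,C\tau]$. By Helly's theorem it converges to a function $\sigma$ as in condition 1 of definition \ref{adm}. Finally $d(c(1),c'(1))^2$ is at most $C$ times the loss on the first four edges. In the limit this loss is at most $\sigma(0+)\le\rho$.\eop

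A \emph{basic object} is a finite sum of shifts of complexes $E_i$ and $E_i\circ L$ with $L\in\cD$. The curve attached to a point of its support is the polygon of the factor $E_i$.

We introduce a second parameter $r>0$. From now on operators, and morphisms of $\cD$, are families indexed by $(r,N)$. Two families are identified if they agree for all small $r$ and, for each such $r$, for almost all $N$. An operator is \emph{admissible} if there is a constant $B$, independent of $r$, such that for each small $r$ every pair chosen from its supports is $B$-admissible. It is \emph{negligible} if moreover all these pairs have delay at least $r$.

Every admissible operator is the sum of a negligible one and one with delays at most $r$. To see this, choose for each element of the $N$-th support data $\sigma,\varphi$ that satisfy definition \ref{adm} with error within $1/N$ of the smallest possible, and put $\rho_N=\int\sigma$. Along any pair the errors tend to zero. By Helly's theorem and lemma \ref{pairs}.1, $\rho_N$ then tends to the delay. Now apply (O1) to the closures of $\{\rho_N\le r\}$ and $\{\rho_N\ge r\}$.

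Let $\cL(F,F')$ be the complex of admissible operators modulo negligible ones. We compose classes by means of representatives with delays at most $r$. By lemma \ref{pairs}.2 this is well defined and associative, so $\cL$ is a differential graded category. It is here that expansiveness is essential.

\begin{hl}\label{same}
For basic objects, $H^*\cL(F,F')$ is the group of families of morphisms $F\to F'$ in $\cD$. This identification respects composition.
\end{hl}
Proof: We write $\alpha,\beta,h$ also for their convolutions with $L$. Each $R_i\circ L$ is an iterated cone of complexes of polygon spaces whose first $N$ radii are $1$, along maps which fix the first $N$ edges. So lemma \ref{peel} holds for these objects with $k=N$.

Let $\phi$ be an admissible operator which is a cycle, with delays in $[\rho_0,\rho_1]$ and $\rho_1\le1/2$. Let $S$ be the saturation of the support of $\alpha\phi\beta$. By lemma \ref{peel},
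$$\alpha\phi\beta=\phi'+d\chi,\qquad\operatorname{supp}\phi'\subset S_N,\quad\operatorname{supp}\chi\subset S .$$
Only those elements of $S$ which consist of $\delta$-geodesics contribute to $\beta\chi\alpha$. They are admissible by lemma \ref{pairs}.3. Using also $h$, we see that $\phi-\beta\phi'\alpha$ is the boundary of an admissible operator with delays in $[\rho_0,\rho_1+1/25]$. We obtain three facts.
\begin{enumerate}[i)]
\item If $\rho_0=r$, then $S_N$ is empty by lemma \ref{pairs}.1. So $\phi$ is the boundary of a negligible operator.
\item If $\phi$ vanishes in $\cD$, then by lemma \ref{peel} the cycle $\phi'$ bounds an operator supported in $Z_N$. Pairs of $\delta$-geodesics in $Z_N$ are admissible with delay $0$. So $\phi$ bounds an admissible operator.
\item Every morphism in $\cD$ is represented by an admissible cycle $\beta\phi'\alpha$ with $\operatorname{supp}\phi'\subset Z_N$. Its delays are at most $1/50$.
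\end{enumerate}
Represent a class of $H^*\cL$ by $\phi$ with delays at most $r$. Then $d\phi$ is negligible. By i) we can correct $\phi$ by a negligible operator to a true cycle with delays at most $1/10$. Suppose a true cycle with delays at most $1/2$ vanishes in $H^*\cL$. After cutting its primitive at delay $r$, it differs from a true boundary by a negligible cycle with delays at most $1/2$. By i) it vanishes in $\cD$. The converse is ii), and iii) gives surjectivity. True cycles with delays at most $1/10$ compose in the same way in both categories.\eop

A \emph{tower} is a sequence of objects $F_0,F_1,\dots$ of $\cL$ with morphisms $n_{ji}:F_i\to F_j$ of degree $1$, for $j>i$, such that
$$dn_{ji}+\sum_{i<k<j}n_{jk}n_{ki}=0 .$$
A morphism of towers is a matrix $(\phi_{ji})$ with $\phi_{ji}=0$ for $j<i-\mathrm{const}$. Each entry of a product is a finite sum, so towers form a differential graded category. We work in its homotopy category. A single object is a tower with one term. By (O4), the functors $F\circ L$ and $F^a$ and the maps $\nu$ and $\mu$ extend to towers.

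\begin{hl}
There is a tower $W$ with terms $E_i$ in which $n_{i+1,i}$ represents the connecting map $K(t_{i+1},t_i)\to K(t_{i+2},t_{i+1})[1]$.
\end{hl}
Proof: Choose $n_{i+1,i}$ by proposition \ref{same} and use induction on $j-i\ge2$. The sum $\sum n_{jk}n_{ki}$ is a cycle of degree $2$ in $\cL(E_i,E_j)$. It is a boundary by proposition \ref{same} and corollary \ref{ext}.\eop

From now on all levels of kernels are positive multiples of $\tau$, unless they are given explicitly. Let $\cS\subset\cD$ be the triangulated subcategory generated by the kernels $K(s,s+\tau)$. It contains all $K(s,t)$, and it is closed under convolution with the $K_t$.

\begin{hl}\label{ff}
The functor $L\mapsto W\circ L$ is fully faithful on $\cS$. For $L=K(s-\tau,s)$ there is an isomorphism $W\circ L\cong E_0\circ K_s$, which is natural in such $L$ when the right side is identified with $K_{t_0}\circ L$.
\end{hl}
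Proof: Let $L=K(s-\tau,s)$ and $A_i=E_i\circ K_s$. In $\cD$ we have $A_i\cong K_{t_i}\circ L$. By (\ref{zero}) and proposition \ref{same},
$$E_i\circ L\cong A_i\oplus A_{i+1}[1].$$
Up to homotopy, $n_{i+1,i}\circ1$ is the projection onto $A_{i+1}[1]$ followed by the inclusion of this summand in the next term. Replace the terms of $W\circ L$ by these sums, and give both copies of $A_i$ the weight $i$. The components of the differential between the two copies of $A_i$, $i\ge1$, are homotopy equivalences. All other components between different summands raise the weight. So these copies cancel in pairs by Gaussian elimination. The series that occur are finite in each entry and lower the index by at most one.

This gives an isomorphism $A_0\to W\circ L$. Its composite with the projection to $E_0\circ L$ is the split injection $\kappa\circ1$. Both the projection and $\kappa\circ1$ are natural in $L$. Hence, for a morphism $\phi$ of any degree between two such kernels, $1_W\circ\phi$ corresponds to $1_{K_{t_0}}\circ\phi$. By proposition \ref{same} and lemma \ref{peel}, our functor is fully faithful on the generators of $\cS$. The five lemma finishes the proof.\eop

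\section{The Initial Direction}

The \emph{initial direction} of a $\delta$-geodesic $c$ is the unit vector at $c(0)$ which points to $c(1)$. By condition 2 of definition \ref{adm}, every morphism of $\cL$ has a representative which changes initial directions by $O(\sqrt r)$.

\begin{lem}\label{act}
Every $\xi\in H^p(S\tM)$ defines morphisms $\xi_F:F\to F[p]$, natural in the tower $F$, with $\xi_{F^a}=(\xi_F)^a$. On a basic object, $\xi_F$ is the cap product with the pullback of $\xi$ by the initial direction.
\end{lem}
Proof: Represent $\xi$ by a normalized Alexander--Spanier cocycle, defined on all tuples of diameter at most some fixed small $\eta$. Cover $S\tM$ by a locally finite family of closed sets of diameter much smaller than $\eta/(p+1)$, and choose a point $v$ in each. Injective sheaves split into summands supported over these sets. Let $e_v$ be the projections, and let $d$ be the total differential of $F$. Put
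$$\xi_F=\sum\xi(v_0,\dots,v_p)\;e_{v_p}\,d\,e_{v_{p-1}}\,d\cdots d\,e_{v_0}.$$
Each entry involves finitely many entries of $d$. So for small $r$ only tuples of diameter less than $\eta$ occur in it.

Apply the same formula to the coboundary of $\xi$. The terms of the inner faces vanish because $\sum_vde_vd=d^2=0$. The two outer faces give the commutator of $d$ and $\xi_F$. So $\xi_F$ is a chain map. Applying this to the cone of a morphism shows that $\xi$ commutes with that morphism up to homotopy.

For $F^a$ use the induced splitting. The additional part of the differential commutes with the $e_v$, so it meets only degenerate tuples and does not contribute. On a basic object $d$ is a map of sheaves. There our formula is Weil's formula \cite{We} for the product with a \v Cech class, with the $e_v$ as partition of unity.\eop

Assume now that $m\ge2$ is the lowest degree in which the reduced cohomology of $\tM$ is not zero, and let $a\in H^m(\tM)$.

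\begin{lem}\label{lift}
Given $R$, if $v$ is large, then $1\circ\kappa:W\circ K_v\to W\circ K(v-2R,v)$ lifts to a morphism $D':W\circ K_v\to(W\circ K(v-2R,v))^a$.
\end{lem}
Proof: Put $j=m+1-n$. The based loop space of $\tM$ has no reduced homology below degree $m-1$, and $j\le m-2$. So $H_j(\Lambda,\tM)=0$. It follows that there is $R'>2R$ such that
\begin{equation}\label{die}
\mbox{a class in }H^j(\Lambda^{<R'})\mbox{ which vanishes on }\tM\mbox{ vanishes on }\Lambda^{<2R}.
\end{equation}
Indeed, for $j<0$ there is nothing to show. For $j=0$, compactness of $M$ shows that all loops in $\Lambda^{<2R}$ contract through loops of uniformly bounded length. For $j=1$ we have $m=n$, so $\tM$ is compact. Then $H_1(\Lambda^{<2R},\tM)$ has finite dimensional image at any higher level, and this image dies at a finite level.

By proposition \ref{ff}, the morphism $\nu$ on $W\circ L$ equals $1\circ\theta_L$ for a morphism $\theta_L:L\to L[m]$, natural in $L\in\cS$. For $L=K(v-\tau,v)$ we have $W\circ L\cong E_0\circ K_v$, which has a transport. So $\theta_L=0$ for this $L$.

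Let $v>R'$. It follows that $\theta_{K(v-R',v)}\kappa$ comes from an element of $\Hom^m(K_v,K(v-R',v-\tau))$. By lemma \ref{hom}, the map $\partial$ identifies $\Hom^m(K_v,K(w,v-\tau))$ with the classes in $H^j(\Lambda^{<v-w})$ which vanish on $\Lambda^{<\tau}\simeq\tM$. So (\ref{die}) and naturality give $\theta_{K(v-2R,v)}\kappa=0$. This means $\nu\,(1\circ\kappa)=0$, and the lift exists.\eop

\begin{hl}\label{key}
Let $\xi\in H^p(S\tM)$ and $R\in\tau\mathbb N$. There is a class $\phi\in H^{p+1-n}(\Lambda^{<R})$ which restricts to $\pi_*\xi$ on the constant loops and satisfies $\bar a\cup\phi=0$.
\end{hl}
Here $\pi_*$ is integration over the fibre.

\medskip\noindent
Proof: Take $v$ from lemma \ref{lift}, and put
$$X_0=W\circ K_v,\qquad X_1=W\circ K(v-2R,v),\qquad X_2=W\circ K(v-R,v).$$
By proposition \ref{ff} and lemma \ref{peel}, for $L\in\cS$ there is a unique $f_L:L\to L[p]$ with $\xi_{X_0\circ L}=1\circ f_L$. It is natural in $L$. Let $L=K(\tau,\tau+R)$ and $f=f_L$, and put
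$$\phi=\partial f\kappa\in\Hom^{p+1}(K_{\tau+R},K_\tau)=H^{p+1-n}(\Lambda^{<R}).$$

We first show $\{f\}=0$. Consider the natural maps
$$X_0\circ L\stackrel{g}{\longrightarrow}X_1\circ L\stackrel{g'}{\longrightarrow}X_2\circ L .$$
By (\ref{zero}), $g'g$ is split injective. The composite of $g'$ with $\partial:X_2\circ L\to W\circ K_{v-R}\circ L[1]$ factors through the map from $W\circ K_{v-2R}\circ L[1]$, which vanishes by (\ref{zero}). Hence $g'=g'ge$ for some $e:X_1\circ L\to X_0\circ L$. The maps $g$ and $g'$ commute with $1\circ f$. Cancelling the injection $g'g$, we obtain
$$eg=1,\qquad e\,(1\circ f)=(1\circ f)\,e .$$
Therefore
$$T=e^a\,\mu\,(D'\circ D):X_0\circ L\to(X_0\circ L)^a$$
is a transport. By the naturality of $\mu$,
$$(1\circ f)^aT-T(1\circ f)=e^a\,\mu\,\big(D'\circ(f^aD-Df)\big).$$
The left side is zero by lemma \ref{act}, since $1\circ f=\xi_{X_0\circ L}$. The right side is $1\circ\{f\}$ followed by the inclusion of $X_0\circ L[m-1]$. This inclusion is split injective because $T$ exists. So $1\circ\{f\}=0$, and $\{f\}=0$ by faithfulness. The transports commute with $\kappa$ and $\partial$. Hence $\{\phi\}=0$, and (\ref{bracket}) gives $\bar a\cup\phi=0$.

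It remains to restrict $\phi$ to $\Lambda^{<\tau}\simeq\tM$. By naturality we may take $R=\tau$ for this, keeping $v$. By proposition \ref{ff} and lemma \ref{act}, the morphism $1_{K_{t_0+v}}\circ f$ is then the cap product with $\xi$ on $E_0\circ K_{v+2\tau}$. Inscribe polygons so that the first edge carries the variable radius. This changes the initial direction by $O(\sqrt\tau)$. So our morphism is $(\xi\cap)\circ1$ on $K(1-\tau,1)\circ K_t$, for the appropriate $t$.

For one edge, $K_s$ is the shifted constant sheaf on $\{d(x,y)<s\}$. So $\partial(\xi\cap)\kappa$ is the coboundary of $\xi$ from the sphere bundle to the disc bundle, which is $\pi_*\xi$ times the Thom class. Right convolution with $K_t$ is an $H^*(\tM)$-linear isomorphism between free modules of rank one, so it preserves this class up to a nonzero scalar. Thus $\phi$ restricts to a nonzero multiple of $\pi_*\xi$. Choose a member of the family $\phi$ for which all these identities hold, and rescale it.\eop

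\section{Expansive Geodesic Flows In Dimension At Least 4}

\begin{satz}\label{main}
Let $M$ be a closed connected Riemannian manifold of dimension $n\ge4$. If its geodesic flow is expansive, then $M$ is aspherical.
\end{satz}
Proof: Suppose that $\tM$ is not contractible. Then it has nonzero reduced cohomology over some field. If $\tM$ is compact, this holds over every field.

\emph{Case 1: $\tM$ is not compact, or $\chi(\tM)\ne\pm1$.} We can choose $\F$ so that the reduced cohomology is not zero and the Euler class of $\tM$ vanishes. In the compact case take $\F=\F_p$ for a prime $p$ dividing $\chi(\tM)$. By the Gysin sequence there is $\xi\in H^{n-1}(S\tM)$ with $\pi_*\xi=1$.

Let $a\ne0$ have the lowest positive degree $m$. The spectral sequence of the path fibration shows that $\bar a$ is not zero on the based loop space. Choose a cycle $z$ of based loops on which $\bar a$ is not zero. For large $R$, this cycle lies in the component of $\Lambda^{<R}$ which contains the constant loops. The class $\phi\in H^0(\Lambda^{<R})$ of proposition \ref{key} equals $1$ on that component. So $\bar a\cup\phi$ is not zero on $z$, a contradiction.

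\emph{Case 2: $\tM$ is compact and $\chi(\tM)=\pm1$.} Take $\F=\mathbb Q$. The cohomology ring is not generated by one element, since otherwise $\chi=0$ or $\chi\ge2$. So the minimal model $(\wedge V,d)$ of $\tM$ can be chosen with two independent closed generators $a,b\in V$, where $a$ has the lowest degree. Since $b$ has positive degree, its product with the Euler class is zero. Hence $b=\pi_*\xi$ for some $\xi$.

Choose a finite complex $Y\supset\tM$ with a map to $\Lambda$ that extends the inclusion of the constant loops and is injective on cohomology in degrees at most $2n$. For large $R$, the groups $H^*(\Lambda^{<R})$ and $H^*(\Lambda)$ have the same image in $H^*(Y)$. So proposition \ref{key} gives $\phi\in H^*(\Lambda)$ which restricts to $b$ and satisfies $\bar a\cup\phi=0$.

By \cite{VS}, the space $\Lambda$ has the model $\wedge(V\oplus\bar V)$ with $d\bar w=-s(dw)$, where $s$ is the derivation with $sw=\bar w$ and $s\bar w=0$. The differential preserves the number of barred factors, and the part of $\phi$ without barred factors is $b$. So $\bar ab$ is exact. By minimality, the only quadratic words with one barred factor in an exact element come from terms $s(dw)$. In these, $\bar ab$ and $a\bar b$ have the same coefficient up to sign. Hence $\bar ab$ is not exact, a contradiction.\eop

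\begin{ko}
Let $M$ be closed of dimension $n\ge4$. No Riemannian metric on $M$ has an expansive geodesic flow if $\pi_1(M)$ is finite, if $\pi_1(M)$ has torsion, or if $\pi_k(M)\ne0$ for some $k\ge2$. In particular, the geodesic flow of a metric with positive Ricci curvature is never expansive.
\end{ko}
Proof: The fundamental group of a closed aspherical manifold is infinite and torsion free. For the last statement use Myers' theorem.\eop

So in these dimensions the two notions compared in \cite{Pr} live on disjoint classes of manifolds. By \cite[Proposition 6.3]{Pr} an equicontinuous geodesic flow has a compact universal cover, and by theorem \ref{main} an expansive one has a contractible universal cover.

\section{Manifolds Of Dimension 3}

The hypothesis $n\ge4$ entered only through corollary \ref{ext}. This gives a weaker result in the remaining dimension.

\begin{satz}
Let $M$ be a closed Riemannian $3$-manifold with expansive geodesic flow. If no nonconstant contractible closed geodesic is a local minimum of length, then $M$ is aspherical.
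\end{satz}
Proof: Since $M$ is compact, the length attains its minimum on each component of $\Lambda^{<R}$. By hypothesis this minimum is a constant loop. So $\Lambda^{<R}$ is connected and $(*)$ holds. The proof of theorem \ref{main} now applies without change.\eop

We do not know whether this hypothesis can be dropped. We also do not prove the full analogue of Paternain's theorem, that an expansive geodesic flow has no conjugate points. Theorem \ref{main} shows that a counterexample of dimension at least $4$ would have to be aspherical.

\section{Acknowledgements}

The starting point was the paper of Pries \cite{Pr}, and several tools come from elsewhere. The kernels $K_t$ are the sheaf quantization of the geodesic flow from \cite{GKS}. Lemma \ref{hom} is an elementary form of the relation between loop space cohomology and Rabinowitz Floer homology \cite{CFO}; compare the loop removal in \cite{GH}. The degree bound in corollary \ref{ext} plays the role of the index conditions under which Floer theory does not depend on a filling, as in \cite{La}. Towers are one-sided twisted complexes in the sense of \cite{BK}, and maps with controlled support go back to \cite{Qu}. The idea of twisting loop space homology by higher homotopy appears in \cite{AFO}.

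\end{document}
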